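\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\I}[1]{\mathbf{1}_{[#1]}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Invasion percolation on graphs of exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary: 60K35; Secondary: 82B43, 60B99, 05C05}

\begin{abstract}
We study invasion percolation on unimodular transitive graphs of exponential growth. The invasions from all the vertices together form the wired minimal spanning forest. Bai, Gu and Peres recently proved that this forest has infinitely many trees on high-dimensional lattices, using estimates that come from the lace expansion. We prove that it has infinitely many trees on every unimodular transitive graph of exponential growth, amenable or not. Moreover, the tree of a given vertex contains on average at most $|S|^{o(1)}$ vertices of any finite set $S$. It follows that multi-source invasion from the boundary of a large finite set leaves no macroscopic tree.

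The proof is non-perturbative. It rests on a gluing inequality for bond percolation on arbitrary graphs, which we prove by analysing a depth-first search.
\end{abstract}

\maketitle

\section{\bf Introduction}

Let $G$ be a connected, locally finite graph with vertex set $V$, whose edges carry independent Uniform$[0,1]$ labels $(U_e)$. Given a finite set $\cS\subset V$ of \emph{sources}, \emph{invasion percolation} grows a forest $F(G,\cS)$ by the following rule.
\begin{itemize}
\item At the outset, the invaded vertices are the sources.
\item At each step, among the edges with exactly one invaded endpoint, accept the one of least label and invade its other endpoint.
\end{itemize}
Write $I(o)$ for the vertex set of $F(G,\{o\})$. When $G$ is infinite, the union of the trees $F(G,\{o\})$ over $o\in V$ is the \emph{wired minimal spanning forest}. Two vertices $x,y$ lie in the same tree of this forest if and only if $I(x)$ and $I(y)$ meet \cite[Propositions 3.3 and 3.4]{LPS}. Write $T(o)$ for the vertex set of the tree containing $o$.

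The basic question about these forests is whether one tree dominates. On the complete graph $K_n$, Logan, Molloy and Pra\l at \cite{LMP} and Addario-Berry and Barrett \cite{AB} showed that the answer changes when the number of sources has order $n^{1/3}$, and the latter paper asks what happens on other highly symmetric graphs. On an infinite graph the question is whether invasions from different sources must meet. It goes back to Newman and Stein \cite{NS}, for whom the number of trees determines the number of ground states of a highly disordered spin glass. Lyons, Peres and Schramm \cite[Section 6]{LPS} ask for which $d$ the forest of $\Z^d$ is connected, and whether on a transitive graph the number of trees is always one or infinity.

The forest is connected on $\Z^2$ \cite{CCN} and on slabs \cite{NTW}. On nonamenable unimodular transitive graphs it has infinitely many trees, by mass-transport arguments that apply to any invariant forest with one-ended trees \cite{BLPS,LPS}. Such arguments cannot work on amenable graphs, which do have invariant one-ended spanning trees. There, disconnectedness was obtained only very recently, by Bai, Gu and Peres \cite{BGP}, for $\Z^d$ with $d\ge 11$ and for sufficiently spread-out lattices with $d\ge7$. Their proof takes as input the mean-field estimate on the critical two-point function, which is known by perturbative methods.

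This paper settles the question for a class of graphs with no small parameter. An infinite transitive graph has \emph{exponential growth} if its balls satisfy $|B(o,R)|\ge e^{\gamma R}$ for some $\gamma>0$ and all integers $R\ge0$. It is \emph{unimodular} if it obeys the mass-transport principle: $\sum_y f(o,y)=\sum_y f(y,o)$ for every $f:V^2\to[0,\infty]$ invariant under automorphisms. Cayley graphs and amenable transitive graphs are unimodular.

\begin{thm}\label{thm:main}
Let $G$ be a unimodular transitive graph of exponential growth.
\begin{itemize}
\item The wired minimal spanning forest of $G$ almost surely has infinitely many trees.
\item For every $\eps>0$ there is $C=C(G,\eps)$ such that $\bE|T(o)\cap S|\le C|S|^\eps$ for all $o\in V$ and all finite $S\subset V$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor:multi}
Let $G$, $\eps$ and $C$ be as above. Let $H$ be a connected induced subgraph of $G$ with $n$ vertices, and let the source set $\cS$ contain every vertex of $H$ with a neighbour outside $H$. Then the tree of $F(H,\cS)$ containing any given vertex has expected size at most $Cn^\eps$, and the size $M$ of the largest tree satisfies $\bE M^2\le Cn^{1+\eps}$.
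\end{cor}

\noindent{\bf Remarks.}

\smallskip\noindent{$\star$} The first assertion is new for amenable graphs, on which the free and wired minimal spanning forests coincide \cite[Proposition 3.5]{LPS}. It covers every Cayley graph of the lamplighter group, and more generally of every finitely generated solvable or linear group that is not virtually nilpotent. To our knowledge, the number of trees had not been determined for any amenable transitive graph of exponential growth.

\smallskip\noindent{$\star$} The second assertion has no analogue on lattices. In the setting of \cite{BGP}, a tree has on average of order $r^6$ vertices in a box of side $r$, which is a positive power of the volume.

\subsection{Overview of the rest of the paper}
Section~\ref{sec:main} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:multi} from Proposition~\ref{prop:key}, which is the second assertion of the theorem with a critical percolation cluster in place of $T(o)$. Section~\ref{sec:key} proves that proposition in three steps, and Section~\ref{sec:conc} describes what remains open.

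\section{\bf From critical percolation to Theorem~\ref{thm:main}}\label{sec:main}

\subsection{Bernoulli percolation}
Unless we say otherwise, $G$ is as in Theorem~\ref{thm:main} and has degree $\Delta$. Constants $c,C>0$ may depend on $G$ and on exponents that have been fixed, and may change from line to line.

Call an edge \emph{$p$-open} if $U_e\le p$, and write $\bP_p$ for the law of the resulting percolation. Let $K(x)$ be the cluster of $x$, and set $\tau_p(x,y)=\bP_p(x\lr y)$ and $\chi(p)=\bE_p|K(o)|$. We treat $\tau_p$ and other kernels as matrices, and write $\tau_p(x,S)=\sum_{y\in S}\tau_p(x,y)$. The edge boundary of a set $W$ is $\partial W$; an edge $e\in\partial W$ has endpoints $e^-\in W$ and $e^+\notin W$.

We use the following standard facts \cite{AN,DCT}. The function $\chi$ is finite and continuous on $[0,p_c)$, and $\bE_p|K(o)|^2\le\chi(p)^3$. Also,
\begin{equation}\label{eq:phi}
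\sum_{e\in\partial W}\bP_{p_c}(x\lr e^-\text{ in }W)\ge1\qquad\text{for all finite $W$ and all }x\in W.
\end{equation}
We need two further results from the literature.

\begin{prop}[Hutchcroft \cite{H1,H2}]\label{prop:hutch}
There are $\delta>0$ and $C$ such that $\bP_{p_c}(|K(o)|\ge n)\le Cn^{-\delta}$ for all $n\ge1$, and $\chi(p)\le C(p_c-p)^{-C}$ for all $p<p_c$.
\end{prop}

The tail bound is proved in \cite{H1}, and \cite{H2} shows that such a bound implies the one on $\chi$. In particular, $p_c<1$ and critical clusters are finite.

\begin{prop}[Gladkov \cite{Gl}]\label{prop:gladkov}
For bond percolation on any finite graph, with any edge probabilities,
\[
\bP(x\lr y\lr z)^2\le 8\,\bP(x\lr y)\,\bP(y\lr z)\,\bP(z\lr x).
\]
\end{prop}

The next proposition is the only other input to the proof of Theorem~\ref{thm:main}.

\begin{prop}\label{prop:key}
For every $\eps>0$ there is $C$ such that $\tau_{p_c}(o,S)\le C|S|^\eps$ for all $o\in V$ and all finite $S\subset V$.
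\end{prop}

It implies that the $j$th largest value of $\tau_{p_c}(o,\cdot)$ is at most $Cj^{\eps-1}$, so that
\begin{equation}\label{eq:lq}
\tau_{p_c}(o,\cdot)\in\ell^q(V)\qquad\text{for every }q>1.
\end{equation}
Our task in this section is to transfer \eqref{eq:lq} to the kernel $\iota(x,z)=\bP(z\in I(x))$.

\subsection{Reaching an infinite cluster}
For $p\in(p_c,1)$, let $\Omega_p$ be the set of vertices in infinite $p$-open clusters. Let $I_p$ be the set of vertices that the invasion from $o$ visits strictly before it first visits $\Omega_p$. Any polynomial bound on $\bE|I_p|$ will be enough for us.

\begin{lem}\label{lem:capture}
For all $p\in(p_c,1)$ we have $\bE|I_p|\le C(p-p_c)^{-6}$.
\end{lem}

\begin{proof}
Let $b=(p-p_c)/2$ and $p'=p_c+b$. We first show that for every set $A$ of $n$ vertices,
\begin{equation}\label{eq:setinf}
\bP_{p'}(A\nlr\infty)\le\exp(-cbn^{1/3}).
\end{equation}
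Fix a finite $W\supset A$, and let $\varphi(x)\ge1$ be the sum in \eqref{eq:phi}. Working at $p_c$, set
\[
Z_e=\sum_{x\in A}\I{x\lr e^-\text{ in }W}/\varphi(x),\qquad e\in\partial W,
\]
so that $\sum_e\bE Z_e=n$. Apply Proposition~\ref{prop:gladkov} in $W$, then the Cauchy--Schwarz inequality, first over $e$ and then over pairs of vertices. With Proposition~\ref{prop:key} for $\eps=1/3$, this gives
\[
\sum_{e}\bE Z_e^2\le\sum_{x,y\in A}\sqrt{8\tau_{p_c}(x,y)}\le n\Big(8\sum_{x\in A}\tau_{p_c}(x,A)\Big)^{1/2}\le Cn^{5/3}.
\]
Hence $\sum_{e\in\partial W}\bP_s(A\lr e^-\text{ in }W)\ge n^2/(Cn^{5/3})= cn^{1/3}$ for all $s\ge p_c$.

We now argue as in \cite{DCT}. For a finite $\Lambda\supset A$, let $W$ be the set of vertices of $\Lambda$ not connected to $V\setminus\Lambda$. Given $W$, the edges inside $W$ have their original law. If $A\subset W$, then each $e\in\partial W$ with $A\lr e^-$ in $W$ is pivotal for $\{A\lr V\setminus\Lambda\}$. By Russo's formula,
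\[
-\frac{d}{ds}\bP_s(A\nlr V\setminus\Lambda)\ge cn^{1/3}\,\bP_s(A\nlr V\setminus\Lambda),\qquad s\ge p_c .
\]
Integrating and letting $\Lambda\uparrow V$ proves \eqref{eq:setinf}.

Let $N_A$ be the number of edges $e\in\partial A$ for which $e^+$ lies in an infinite $p'$-open cluster of $G-A$. Then $\bP_{p'}(A\nlr\infty)=\bE(1-p')^{N_A}$. Since $p'\le(1+p_c)/2$, we may choose $k=c'bn^{1/3}$, with $c'>0$ small, so that $\bP(N_A<k)\le\exp(-cbn^{1/3})$.

Let $A_n$ consist of the first $n$ invaded vertices. The event $\{A_n=A\}$ depends only on edges that touch $A$, so it is independent of $N_A$. The same bound therefore holds for $\bP(N_{A_n}<k)$.

If $|I_p|\ge n$, then there are exactly $N_{A_n}$ edges between $A_n$ and $\Omega_{p'}$, and none is $p$-open. Following \cite{HPS}, condition on the set of $p'$-open edges and reveal the labels of edges of $\partial\Omega_{p'}$ as the invasion arrives at them. Each is at most $p$ with conditional probability at least $b$. Thus
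\[
\bP(|I_p|\ge n)\le\bP(N_{A_n}<k)+(1-b)^k\le2\exp(-cb^2n^{1/3}),
\]
and the lemma follows by summing over $n$.
\end{proof}

\subsection{A renewal inequality and the proof of Theorem~\ref{thm:main}}
For $j\ge0$ let $p_j=p_c+2^{-j}(1-p_c)$, and for $j\ge1$ let $f_j(z)=\bP(z\in I_{p_j})$. Let $\mathsf A$ be the adjacency matrix of $G$ and let $\mathsf T=\tau_{p_c}\mathsf A$. The following is a variant of inequalities in \cite[Lemma 4.1]{BGP}.

\begin{lem}\label{lem:renewal}
For all $j\ge1$ we have $f_j\le\tau_{p_c}(o,\cdot)+3\sum_{i=1}^j2^{-i}\,\mathsf Tf_i$.
\end{lem}

\begin{proof}
Fix a finite $\Lambda\ni o$. Let $\Omega$ be the set of vertices joined to $V\setminus\Lambda$ by a $p_j$-open path, and let $I'\subset I_{p_j}$ be the set of vertices invaded before $\Omega$ is reached. As $I'\uparrow I_{p_j}$ when $\Lambda\uparrow V$, it suffices to bound $\bP(z\in I')$. Given $\Omega$, the edges that do not touch $\Omega$ have independent uniform labels.

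The invasion fills each critical cluster that it enters before it accepts another label above $p_c$. Given $\Omega$ and the history up to an entrance at $w\notin\Omega$, the new cluster is the critical cluster of $w$ in the graph with $\Omega$ and the earlier clusters deleted, and no label of this graph has been inspected. It contains $z$ with probability at most $\tau_{p_c}(w,z)$. So
\[
\bP(z\in I')\le\tau_{p_c}(o,z)+\sum_{(u,w):\,u\sim w}\bP(\cA_{u,w})\,\tau_{p_c}(w,z),
\]
where $\cA_{u,w}$ is the event that $w\in I'$ is invaded from $u$ and $U_{uw}>p_c$.

We split $\cA_{u,w}$ according to the value of $U_{uw}$. Given $\Omega\not\ni u,w$, the event that $u$ lies in $I'$ and is invaded before $w$ is independent of $U_{uw}$. Labels in $(p_c,p_j]$ therefore contribute at most $2^{-j}f_j(u)$.

If instead $uw$ is accepted from $u$ with label in $(p_i,p_{i-1}]$, where $1\le i\le j$, then all boundary labels exceed $p_i$ at that moment. So $u\in I_{p_i}$, and $u$ is invaded before $w$. Given $U_{uw}>p_i$, this last event is independent of $U_{uw}$. These labels contribute at most
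\[
\frac{p_{i-1}-p_i}{1-p_i}\,f_i(u)\le2^{1-i}f_i(u).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Young's inequality, a kernel whose rows and columns are uniformly bounded in $\ell^s$ for each $s>1$ maps $\ell^r$ boundedly to $\ell^{r'}$ whenever $1\le r<r'$. By \eqref{eq:lq}, this applies to every positive power of $\mathsf T$.

Fix $q>1$ and let $N_k(j)=\|\mathsf T^kf_j\|_q$. Lemma~\ref{lem:capture} gives $N_7(j)\le C\|f_j\|_1\le C2^{6j}$, and Lemma~\ref{lem:renewal} gives
\[
N_k(j)\le C+3\sum_{i=1}^j2^{-i}N_{k+1}(i),\qquad0\le k\le6.
\]
By downward induction, $N_k(j)\le C2^{(k-1)j}$ for $2\le k\le7$. Then $N_1(j)\le Cj$, and finally $N_0(j)\le C$. The function $p\mapsto\bP_p(o\lr\infty)$ is right-continuous and vanishes at $p_c$, so $I_{p_j}\uparrow I(o)$ almost surely. Hence $\iota(o,\cdot)\in\ell^q$ for all $q>1$. By the mass-transport principle the same holds for $\iota(\cdot,o)$.

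We finish with the comparison of Newman and Stein \cite{NS}. Run the invasions from $o$ and $y$ in alternating steps. Until they come within distance one of each other they inspect disjoint sets of edges, and so evolve as independent copies. Therefore
\[
\bP(y\in T(o))\le\sum_{z,z':\,\mathrm{dist}(z,z')\le1}\iota(o,z)\,\iota(y,z').
\]
By Young's inequality, the right side is in $\ell^q$ as a function of $y$, for every $q>1$. H\"older's inequality now gives $\bE|T(o)\cap S|\le C|S|^{1-1/q}$, which is the second assertion.

It also follows that $\bP(y\in T(o))\to0$ as $\mathrm{dist}(o,y)\to\infty$. For each $k$, we can thus choose $k$ vertices that lie in distinct trees with probability as close to one as we wish. This proves the first assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:multi}]
Suppose the invasion on $H$ from $\cS$ reaches $v$ through the edge $e$. The cluster of $v$ in $H$ formed by labels below $U_e$ contains no previously invaded vertex, and hence no source. It is therefore also the cluster of $v$ in $G$ formed by these labels, and $e$ is its boundary edge of least label. So $e$ belongs to $F(G,\{v\})$.

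Thus $F(H,\cS)$ is contained in the wired minimal spanning forest. Both claims follow from Theorem~\ref{thm:main}, the second because $M^2\le\sum_{x\in H}|T(x)\cap H|$.
\end{proof}

\section{\bf Proof of Proposition~\ref{prop:key}}\label{sec:key}

The first step reduces the proposition to a weak escape estimate: a subcritical cluster has at least a polynomially small chance of leaving any set of polynomial size. The second step proves this estimate using exponential growth and a gluing inequality. The third step proves the gluing inequality.

\subsection{Step 1: reducing to an escape estimate}

\begin{prop}\label{prop:escape}
For every $A\ge1$ there is $\chi_0>2$ such that the following holds. If $p<p_c$ and $\chi=\chi(p)\ge\chi_0$, then
\[
\tau_p(o,V\setminus S)\ge\chi^{-2}\qquad\text{for all $o\in V$ and all $S\subset V$ with }|S|\le\chi^A.
\]
\end{prop}

The point is that the exponent $2$ does not depend on $A$. To use the proposition we introduce \emph{depth-first search} of a finite cluster $K(a)$. The search starts by discovering $a$. On discovering a vertex $v$, it orders the edges at $v$ uniformly at random and examines them in turn, skipping any whose other endpoint is already discovered. When it finds an open edge, it discovers the other endpoint, declares it a \emph{child} of $v$, and completes the search from that child before resuming at $v$.

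Write $\cF_v$ for the information available at the moment $v$ is discovered, before its edges are ordered. Write $G_v$ for the graph obtained by deleting all vertices discovered before $v$, and $K_v$ for the set consisting of $v$ and its descendants. Given $\cF_v$, the unexamined edges have their original law; they include all edges of $G_v$. Moreover, $K_v$ is the cluster of $v$ in $G_v$. Sums over $v$ below run over discovered vertices.

\begin{lem}\label{lem:count}
Let $p<p_c$ and $m\ge1$. For all $a\in V$ and all finite $S\subset V$,
\[
\sum_{x\in S}\tau_p(a,x)\,\bE_p\big[|K(x)|\,;\,|K(x)\cap S|\le m\big]\le m\chi(p).
\]
\end{lem}

\begin{proof}
Fix $b\in V$ and search from $a$. Let $\cA_v(x)$ be the event that $x\lr b$ in $G_v$ but not in $G_v-v$, and that the cluster of $b$ in $G_v$ has at most $m$ vertices in $S$. We can compute $\bP(\cA_v(x)\mid\cF_v)$ by testing this event in an independent configuration $\omega'$, the same one for all $v$.

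Suppose that $x$ is discovered, and that in $\omega'$ we have $x\lr b$ and $|K(x)\cap S|\le m$. The connection in $\omega'$ is broken by one of the deletions, and the test succeeds for that $v$. Hence
\[
\tau_p(a,x)\,\bP_p(x\lr b,\,|K(x)\cap S|\le m)\le\bE\sum_v\bP(\cA_v(x)\mid\cF_v)=\bE\sum_v\I{\cA_v(x)}.
\]
For each $x$, at most one of the events $\cA_v(x)$ occurs. The clusters of $b$ in the graphs $G_v$ decrease as the search proceeds. So all $x\in S$ for which some $\cA_v(x)$ occurs lie in the first of these clusters to have at most $m$ vertices in $S$. There are no such $x$ unless $a\lr b$. Summing over $x\in S$ thus gives at most $m\tau_p(a,b)$, and it remains to sum over $b$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
We first show that for every $\eps>0$, uniformly over $p<p_c$ and finite $S$,
\begin{equation}\label{eq:sub}
\tau_p(o,S)\le C\big(|S|\chi(p)\big)^\eps.
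\end{equation}
Write $\chi=\chi(p)$, and let $S'$ be the set of $y$ with $\bE_p[|K(y)|;K(y)\cap S\ne\emptyset]>\chi/2$. The sum of these expectations over all $y$ is at most $|S|\,\bE_p|K(o)|^2\le|S|\chi^3$, so $|S'|\le2|S|\chi^2$. Fix $A\ge1$ and set
\[
n=\max\{\chi_0,(2|S|\chi^2)^{1/A}\},\qquad m=\lceil C_1n^{7/\delta}\rceil .
\]
Here $\chi_0$ is from Proposition~\ref{prop:escape}, and $C_1$ is chosen using Proposition~\ref{prop:hutch} so that $\bP_p(|K(o)|>m)\le n^{-7}/4$. We claim that
\begin{equation}\label{eq:nm}
\tau_p(o,S)\le32\Delta n^2m^3.
\end{equation}
Since $A$ is arbitrary and $\delta$ does not depend on $A$, this implies \eqref{eq:sub}. We may assume that $\chi\ge8n^2m^2$, as otherwise the claim is trivial. Path counting gives $\chi(1/(2\Delta))\le2$, so $p\ge1/(2\Delta)$.

Choose $p'<p$ with $\chi(p')=n$. Fix $x\in V$, and let $K'\subset K$ be its clusters at $p'$ and at $p$. Proposition~\ref{prop:escape} gives $\bE|K'\setminus S'|\ge n^{-2}$. By the Cauchy--Schwarz inequality, $\bE[|K'|;|K|>m]\le(n^3\cdot n^{-7}/4)^{1/2}=n^{-2}/2$. Hence
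\begin{equation}\label{eq:Y}
\sum_{y\notin S'}\bP(y\in K,\,|K|\le m)\;\bE_p\big[|K(y)|;K(y)\cap S=\emptyset\big]\ge\frac{\chi}{4n^2}.
\end{equation}

For $e\in\partial K$, let $K^e$ be the cluster of $e^+$ in $G-K$. Given $K$, the edges of $G-K$ have their original law. In an independent configuration, the cluster of a vertex $y\in K$ consists of part of $K$ together with some clusters of $G-K$ adjacent to $K$. So the left side of \eqref{eq:Y} is at most
\[
m^2+m\,\bE\Big[\I{|K|\le m}\sum_{e\in\partial K}|K^e|\,\I{K^e\cap S=\emptyset}\Big].
\]
For each term of the last sum, open the edge $e$; this costs a factor $(1-p)/p\le2\Delta$. The new cluster of $x$ has at least $|K^e|$ vertices, at most $m$ of them in $S$, and $e$ is a bridge of it with at most $m$ vertices on the side of $x$. A cluster has at most $2m$ such bridges, since their $x$-sides are nested if it has more than $2m$ vertices. Writing $w(x)=\bE_p[|K(x)|;|K(x)\cap S|\le m]$, we obtain
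\[
\frac{\chi}{4n^2}\le m^2+4\Delta m^2w(x),\qquad\text{and so}\qquad w(x)\ge\frac{\chi}{32\Delta n^2m^2}.
\]
Lemma~\ref{lem:count} now gives \eqref{eq:nm}, and hence \eqref{eq:sub}.

It remains to pass to $p_c$. By \eqref{eq:sub}, the $j$th largest value of $\tau_p(o,\cdot)$ is at most $C\chi^\eps j^{\eps-1}$. Taking $\eps$ small and using Proposition~\ref{prop:hutch}, we get $\|\tau_p(o,\cdot)\|_2^2\le C(p_c-p)^{-1/2}$. Russo's formula and the BK inequality, applied on finite subgraphs exhausting $G$, then give
\[
\tau_{p_c}(o,y)-\tau_p(o,y)\le\int_p^{p_c}(\tau_s\mathsf A\tau_s)(o,y)\,ds\le\Delta\int_p^{p_c}\|\tau_s(o,\cdot)\|_2^2\,ds\le C(p_c-p)^{1/2}.
\]
Sum over $y\in S$ with $p=p_c(1-|S|^{-2})$. Since $\chi(p)\le C|S|^C$, with an exponent that does not depend on $\eps$, the result follows from \eqref{eq:sub}.
\end{proof}

\subsection{Step 2: planting paths}
We now state the gluing inequality. It holds on every graph.

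\begin{prop}\label{prop:glue}
There is an absolute constant $c_0>0$ with the following property. Let $\tau$ be the two-point function of bond percolation on a countable graph, with any edge probabilities in $[0,1]$. Let $h=\tau\phi$, where $\phi$ is a non-negative function on the vertices. Let $Y$ be a finite set of vertices, and suppose that $h(y)\ge t$ and $\tau(y,Y)\le\kappa$ for all $y\in Y$, where $t,\kappa>0$. Then for every vertex $a$,
\[
h(a)\ge c_0\,t\,\tau(a,Y)/\kappa.
\]
\end{prop}

For a single vertex $Y=\{y\}$ this follows from the Harris inequality. It resembles the inequality proposed by Kozma and Nitzan \cite{KN}, in which $\bP(a\lr Y)$ takes the place of $c_0\tau(a,Y)/\kappa$. The difference matters here, because we will use sets $Y$ that $K(a)$ need not be likely to meet.

\smallskip
For the rest of this step, fix $A\ge1$ and $p<p_c$ with $\chi=\chi(p)$ large in terms of $A$ and $G$. Let $|S|\le\chi^A$. The kernel $D=\tau_p/\chi$ is symmetric and stochastic. Define
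\[
h(z)=D(z,V\setminus S),\qquad S_t=\{z\in V:h(z)<t\}.
\]
Since $\sum_zD(z,S)=|S|$, we have
\begin{equation}\label{eq:half}
|S_{1/2}|\le2\chi^A.
\end{equation}
To prove Proposition~\ref{prop:escape}, we assume that
\begin{equation}\label{eq:contra}
h(o)<\chi^{-3}
\end{equation}
and derive a contradiction. Call $x$ and $y$ \emph{close} if $\tau_p(x,y)\ge\chi^{-A-2}$. By \eqref{eq:contra}, the vertices not close to $o$ have $D(o,\cdot)$-mass at most $\chi^{-3}+|S|\chi^{-A-3}$. So by transitivity,
\begin{equation}\label{eq:close}
D(x,\{y:y\text{ is not close to }x\})\le2\chi^{-3}\qquad\text{for all }x\in V.
\end{equation}

Let $r=\lfloor\log\chi/(4\log(2\Delta))\rfloor$, so that $p^r\ge\chi^{-1/4}$. Suppose that for each $y\in V$ we are given a random path $\pi_y=(\pi_y(0),\dots,\pi_y(r))$ starting at $y$, whose consecutive vertices are equal or adjacent. Suppose also that
\begin{equation}\label{eq:balanced}
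\sum_{y\in V}\bP(\pi_y(i)=z)=1\qquad\text{for all }0\le i\le r\text{ and }z\in V.
\end{equation}
We then call $Q(y,z)=\bP(\pi_y(r)=z)$ a \emph{balanced kernel}. The identity is an example.

Opening a path of length $r$ costs a power of $\chi$. The next lemma shows that, after averaging with $D$, one may move along such a path at a cost of only $\log^2\chi$.

\begin{lem}\label{lem:plant}
Assume \eqref{eq:contra}. There is $\Theta\in[1,C\log^2\chi]$ such that for every balanced kernel $Q$ and all $\chi^{-2}\le s\le t\le1$,
\[
(DQ)(a,V\setminus S_t)\le\Theta\,s/t\qquad\text{for all }a\in S_s.
\]
\end{lem}

\begin{proof}
Let $\rho=\chi^{-1/2}$ and $w=\rho p^r$, so that $w\chi\ge1$. For each of the finitely many $y$ close to $a$, sample the path $\pi_y$. If it ends outside $S_t$, \emph{select} it with probability $\rho p^{r-|\pi_y|}$, where $|\pi_y|$ is its number of distinct edges. Make these choices independently of each other and of the percolation. Then reveal the states of all edges on selected paths, and let $\cG$ be the resulting information.

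Let $Y_0$ be the set of $y$ whose path is selected and entirely open. For $y$ close to $a$,
\begin{equation}\label{eq:Y0}
\bP(y\in Y_0)=w\,Q(y,V\setminus S_t).
\end{equation}
Given $\cG$, the configuration is again a bond percolation. Let $\tau'$ be its two-point function, and let $h'(z)=\tau'(z,V\setminus S)/\chi$. Set $\kappa=8w(r+1)^2\chi$ and
\[
Y=\{y\in Y_0:\ h'(y)\ge t/2,\ \tau'(y,Y_0)\le\kappa\}.
\]
We will apply Proposition~\ref{prop:glue} to $\tau'$ and $Y$, so we must show that little is lost in passing from $Y_0$ to $Y$. Fix $y$ and a path $\pi$, and let $\bP^*$ be the law conditioned on $\{y\in Y_0,\pi_y=\pi\}$. Under $\bP^*$, the edges of $\pi$ are open, while all other edges and choices keep their laws.

By \eqref{eq:balanced}, an edge off $\pi$ is revealed with probability at most $\rho(r+1)$. Recall the relative entropy form of Shearer's inequality \cite{CGFS}, which follows from the chain rule. If $\mu$ is a product measure and a random set $R$ contains each coordinate with probability at most $\beta$, then the marginals on $R$ satisfy $\bE H(\nu_R\,|\,\mu_R)\le\beta H(\nu\,|\,\mu)$ for every probability measure $\nu$. Apply this to the edges off $\pi$, with $\nu$ their law given $x\lr z$, and then use Pinsker's inequality. If $x$ and $z$ are close, then $H(\nu\,|\,\mu)=-\log\bP^*(x\lr z)\le(A+2)\log\chi$, so
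\begin{equation}\label{eq:shearer}
\bE^*\big|\tau'(x,z)-\bP^*(x\lr z)\big|\le\eta\,\bP^*(x\lr z),\qquad\eta^2=2\rho(r+1)(A+2)\log\chi.
\end{equation}
For $\chi$ large, $\eta\le1/16$.

Let $y'$ be the end of $\pi$, so that $h(y')\ge t$ and $h'(y)=h'(y')$. Restrict the sum defining $h'(y')$ to vertices close to $y'$. By \eqref{eq:close}, the restricted sum has $\bP^*$-mean at least $t-2\chi^{-3}\ge3t/4$. So \eqref{eq:shearer} and Markov's inequality give $\bP^*(h'(y)<t/2)\le3\eta$.

Next, $\bE^*\tau'(y,Y_0)=\sum_z\bP^*(z\in Y_0,\,y\lr z)$. By \eqref{eq:balanced}, the terms with $z\ne y$ in which $\pi_z$ meets $\pi$ contribute at most $\rho(r+1)^2$. Given a path $\pi_z$ disjoint from $\pi$, the event that the vertex sets of the two paths are connected does not depend on the edges of either path. The conditional probability of $\{z\in Y_0,\,y\lr z\}$ is then at most $w\sum_{u\in\pi,\,u'\in\pi_z}\tau_p(u,u')$. Using \eqref{eq:balanced} again,
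\[
\bE^*\tau'(y,Y_0)\le1+\rho(r+1)^2+w(r+1)^2\chi\le\kappa/4.
\]
Thus $\bP^*(y\in Y)\ge3/4-3\eta$. Since $a$ and $y$ are close, \eqref{eq:shearer} yields
\[
\bE^*[\tau'(a,y);\,y\in Y]\ge(3/4-4\eta)\,\bP^*(a\lr y)\ge\tau_p(a,y)/2.
\]

Now Proposition~\ref{prop:glue} and \eqref{eq:Y0} give
\[
h(a)=\bE h'(a)\ge\frac{c_0t}{2\kappa}\,\bE\tau'(a,Y)\ge\frac{c_0t}{32(r+1)^2}\sum_{y\text{ close to }a}D(a,y)\,Q(y,V\setminus S_t).
\]
The small factor $w$ has cancelled. By \eqref{eq:close}, the omitted vertices $y$ add at most $2\chi^{-3}\le s/t$ to the sum. As $h(a)<s$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:escape}]
Assume \eqref{eq:contra}, and let $\chi^{-2}\le s$ and $2\Theta s\le t\le1$. Lemma~\ref{lem:plant} for the identity kernel shows that $D(y,S_{2\Theta s})\ge1/2$ for all $y\in S_s$. Since $D$ is symmetric, a second application gives, for every balanced $Q$,
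\begin{equation}\label{eq:flux}
\sum_{y\in S_s}Q(y,V\setminus S_t)\le2\sum_{a\in S_{2\Theta s}}(DQ)(a,V\setminus S_t)\le4\Theta^2\,\frac st\,|S_{2\Theta s}|.
\end{equation}

Choose $t_0\in[\chi^{-2},1/2]$ that maximizes $t^{-2A}|S_t|$ on this interval to within a factor of $2$. Then
\begin{equation}\label{eq:slow}
|S_t|\le2(t/t_0)^{2A}|S_{t_0}|\qquad\text{for }t_0\le t\le1/2.
\end{equation}
Since $o\in S_{\chi^{-2}}$, we have $t_0^{-2A}|S_{t_0}|\ge\chi^{4A}/2$. With \eqref{eq:half}, this forces $t_0\le1/\chi$ when $\chi$ is large.

By exponential growth there is an integer $L$, depending only on $A$ and $G$, such that $|B(o,Lr)|>4\chi^A$ when $\chi$ is large. Define $t_1,\dots,t_L$ by
\[
t_{j+1}=16L\Theta^2\,(2\Theta t_j/t_0)^{2A}\,t_j.
\]
The ratio $t_L/t_0$ is at most a fixed power of $\log\chi$, so $t_L\le1/2$ when $\chi$ is large.

We now average over geodesics, as in the isoperimetric argument of Coulhon and Saloff-Coste \cite{CSC}. Under $\bP^z$, let $(Z_i,0\le i\le Lr)$ follow a uniformly chosen geodesic from $z$ to a uniform point of $B(z,Lr)$, and then stay at that point. By the mass-transport principle, the law of each $Z_i$ under the measure $\sum_z\bP^z$ is counting measure. So under this measure, the conditional law $Q_j$ of $Z_{(j+1)r}$ given $Z_{jr}$ is a balanced kernel. By \eqref{eq:flux} and \eqref{eq:slow},
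\[
\sum_{z\in S_{t_0}}\bP^z(Z_{Lr}\notin S_{t_L})\le\sum_{j=0}^{L-1}\sum_{y\in S_{t_j}}Q_j(y,V\setminus S_{t_{j+1}})\le L\cdot\frac{|S_{t_0}|}{2L}=\frac{|S_{t_0}|}2.
\]
But $Z_{Lr}$ is uniform on a set of more than $4\chi^A$ vertices, so by \eqref{eq:half} each term on the left exceeds $1/2$. As $S_{t_0}$ is finite and contains $o$, this is a contradiction.
\end{proof}

\subsection{Step 3: the gluing inequality}
We now prove Proposition~\ref{prop:glue}. Depth-first search is also the tool behind Proposition~\ref{prop:gladkov}. That inequality has been combined with Cauchy--Schwarz for gluing in three-dimensional percolation in \cite{QM}.

By exhaustion we may assume that the graph is finite. Replace each vertex by a path of always-open edges, and attach the original edges to distinct vertices of this path. Also attach, by always-open edges at further distinct vertices, separate leaves to play the roles of $a$, of the points of $Y$ and of the points of the support of $\phi$. This changes no connection probability. So we may assume that \emph{all degrees are at most three, and $\{a\}$, $Y$ and the support of $\phi$ are disjoint sets of leaves}.

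Define $m(x)=t/(\kappa h(x))$ and $\psi(x)=m(x)h(x)=t/\kappa$ for $x\in Y$, and let both vanish elsewhere. By hypothesis $\tau\psi\le t\le h$ on $Y$, and so
\begin{equation}\label{eq:g}
m\cdot(\tau g)\le\psi\quad\text{for }g\in\{\phi,\psi\},\qquad\text{with equality for }g=\phi.
\end{equation}
Set $\Phi=\tau\phi(a)$ and $\Psi=\tau\psi(a)$. We must show that $\Psi\le C\Phi$ for an absolute constant $C$.

\subsubsection{An identity}
Run the depth-first search from $a$. Let $\tau_v$ be the two-point function of $G_v$, extended by zero, and write $\Phi_v=\tau_v\phi(v)$ and $\Psi_v=\tau_v\psi(v)$. A vertex counts as its own ancestor. For discovered $x$ and $y$, let $x\wedge y$ be their last common ancestor. Set
\[
X_v(x)=\bP(x\in K(a)\mid\cF_v).
\]
Let $s_v(x,b)$ be the probability, given $\cF_v$, that $x\lr b$ in $G_v$ but not in $G_v-v$. For distinct leaves $x,b\ne a$, this event says exactly that both are discovered and $x\wedge b=v$.

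The sum $\sum_vs_v(x,b)$ telescopes to $\tau(x,b)$ minus the two-point function of the graph with $K(a)$ deleted. It is thus at most $\tau(x,b)$, with equality if $x\in K(a)$. Since $s_v(x,b)$ is $\cF_v$-measurable, for every vertex $z$ we have
\begin{equation}\label{eq:identity}
\bE\sum_vX_v(z)\,s_v(x,b)=\bE\Big[\I{z\in K(a)}\sum_vs_v(x,b)\Big]\le\tau(a,z)\,\tau(x,b),
\end{equation}
with equality if $z=x$. The same holds, given $\cF_v$, for the search of $K_v$ in $G_v$.

For a discovered leaf $b\neq a$, and for any discovered vertex $v$, define
\[
\ell_b=\sum_{x\in K(a)\setminus\{b\}}m(x)X_{x\wedge b}(x),\qquad
\Lambda_v=\sum_{x\text{ discovered before }v}m(x)X_{x\wedge v}(x).
\]
Then $\Lambda_v$ is $\cF_v$-measurable, and $\Lambda_v\le\Lambda_b\le\ell_b$ for such leaves $b\in K_v$. Given that $x\wedge b=v$, the vertex $v$ has exactly two edges in $G_v$, one leading to $x$ and one to $b$. They are examined in uniformly random order, so $x$ is discovered first with conditional probability $1/2$. Therefore \eqref{eq:identity} and \eqref{eq:g} give
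\begin{equation}\label{eq:first}
\bE\sum_{b\in K(a)}\phi(b)\Lambda_b=\frac\Psi2,\qquad\qquad\bE\sum_{y\in K(a)}\psi(y)\ell_y\le\Psi.
\end{equation}
Since $\bE\sum_{b\in K(a)}\phi(b)=\Phi$, we would be done if $\Lambda_b$ were bounded. We will use the second relation in \eqref{eq:first} to control the subtrees in which it is large.

\subsubsection{Attachments}
Consider the moment at which $v$ is discovered, and let $x$ be a vertex of $G_v$. Say that $x$ is \emph{attached to $v$} if $x\in K_v$. Say that it is attached to a strict ancestor $u$ of $v$ if an unexamined open edge joins $u$ to the cluster of $x$ in $G_v$. Then $x\in K(a)$ if and only if $x$ is attached to some ancestor of $v$, and $x\wedge v$ is the deepest such ancestor.

For an ancestor $u$ of $v$, let $X_v^u(x)$ be the probability, given $\cF_v$, that $x$ is attached to some ancestor of $u$. This increases with the depth of $u$, and $X_v^v(x)=X_v(x)$. All the edges involved were also unexamined when $u$ was discovered, so
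\begin{equation}\label{eq:mono}
X_v^u(x)\le X_u(x).
\end{equation}

For $g\in\{\phi,\psi\}$, define
\[
\Gamma_v=\sum_{x\in G_v}m(x)X_v(x)^2,\qquad R_v(g)=\sum_{x,b}m(x)X_v(x)\,g(b)\,\bP(x,b\in K_v\mid\cF_v).
\]
By Proposition~\ref{prop:gladkov} in $G_v$, the Cauchy--Schwarz inequality and \eqref{eq:g},
\begin{equation}\label{eq:cross}
R_v(g)^2\le8\,\Gamma_v\,\tau_vg(v)\sum_{x,b}\tau_v(v,x)\,m(x)\,\tau(x,b)\,g(b)\le8\,\Gamma_v\,\Psi_v\,\tau_vg(v).
\end{equation}

Let $\lambda=128$. Call $v$ \emph{heavy} if $\max(\Gamma_v,\Lambda_v)\ge\lambda$, and \emph{light} otherwise. Let $\cH$ be the set of heavy vertices whose strict ancestors are all light. The event $\{v\in\cH\}$ is $\cF_v$-measurable, and the sets $(K_v,v\in\cH)$ are disjoint. In particular, $\bE\sum_{v\in\cH}\Phi_v\le\Phi$.

\begin{lem}\label{lem:heavy}
We have $\bE\sum_{v\in\cH}\max(\Gamma_v,\Lambda_v)\,\Psi_v\le4\Psi$.
\end{lem}

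\begin{proof}
Let $E_v=\bE[\sum_{y\in K_v}\psi(y)\ell_y\mid\cF_v]$. By \eqref{eq:first}, $\bE\sum_{v\in\cH}E_v\le\Psi$. Since $\Lambda_v\Psi_v\le E_v$, it suffices to show that $\Gamma_v\Psi_v\le4E_v$ when $\Gamma_v\ge\lambda$.

Condition on $\cF_v$. For $x\in G_v$, let $Z_x=X_v^{x\wedge v}(x)$ if $x\in K(a)$, and let $Z_x=0$ otherwise. This is an increasing function of the unexamined edges. Take two independent copies of those edges. With probability at least $X_v(x)^2/2$, the vertex $x$ is attached in both, and its deepest attachment in the second is no deeper than in the first. So $\bE[Z_x\mid\cF_v]\ge X_v(x)^2/2$, and the Harris inequality gives
\[
\bE[Z_x;\,y\in K_v\mid\cF_v]\ge\tfrac12X_v(x)^2\,\tau_v(v,y).
\]
If $x\in K_v$ then $Z_x=X_v(x)$. If $y\in K_v$ and $x\in K(a)\setminus K_v$, then $x\wedge y=x\wedge v$, and $Z_x\le X_{x\wedge y}(x)$ by \eqref{eq:mono}. Multiply by $m(x)\psi(y)$, sum, and use \eqref{eq:cross} to get
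\[
\tfrac12\Gamma_v\Psi_v\le R_v(\psi)+E_v\le\sqrt{8\Gamma_v}\,\Psi_v+E_v.
\]
When $\Gamma_v\ge128$ we have $\sqrt{8\Gamma_v}\le\Gamma_v/4$, and the claim follows.
\end{proof}

We must also bound the amount by which $\Lambda_v$ can overshoot $\lambda$. The first child $u'$ of a vertex $u$ has $\Lambda_{u'}=\Lambda_u$. If $u$ has a second child $u''$, then $\Lambda_{u''}=\Lambda_u+J_u$, where
\[
J_u=\sum_{x\in K_{u'}}m(x)X_u(x).
\]
If $u$ has no second child, we set $J_u=0$ and $K_{u''}=\emptyset$.

\begin{lem}\label{lem:jump}
We have $\bE\sum_{u\text{ \rm light}}J_u^2\sum_{b\in K_{u''}}\phi(b)\le\sqrt2\,(\lambda+1)\Psi$.
\end{lem}

\begin{proof}
Condition on $\cF_u$, where $u$ is light and has two edges in $G_u$. Condition also on their order $uu_1,uu_2$, on the state of $uu_2$, and on the cluster $K^*$ of $u_2$ in $G_u-u$. For $b$ to contribute, $uu_2$ must be open, with $b\in K^*$ and $u_1\notin K^*$.

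In that case the edges of $G_u-K^*$ keep their original law, and $J_u$ is the sum of $m(x)X_u(x)$ over the cluster of $u$ in this graph. Let $P(x)$ be the conditional probability that $x$ lies in this cluster. By Proposition~\ref{prop:gladkov} and the inequality of arithmetic and geometric means, the conditional expectation of $J_u^2$ is at most
\begin{multline*}
\sqrt8\sum_{x,y\in G_u}m(x)m(y)X_u(x)X_u(y)\sqrt{P(x)P(y)\tau(x,y)}\\
\le\sqrt2\sum_{x,y\in G_u}m(x)m(y)\Big(X_u(x)P(x)X_u(y)^2+X_u(x)\tau(x,y)P(y)\Big).
\end{multline*}
Given $\cF_u$, the expectation of $P(x)$ on the event above is at most $s_u(x,b)$, for each $x\in Y$. Since $\Gamma_u<\lambda$, we obtain
\begin{multline*}
\bE[J_u^2;\,b\in K_{u''}\mid\cF_u]\le\sqrt2\,\lambda\sum_xm(x)X_u(x)s_u(x,b)\\
+\sqrt2\sum_{x,y}m(x)\tau(x,y)m(y)X_u(x)s_u(y,b).
\end{multline*}
Multiply by $\phi(b)$, sum over $u$ and $b$, and take expectations using \eqref{eq:identity} and \eqref{eq:g}. The first term gives $\sqrt2\lambda\Psi$. The second gives at most $\sqrt2\sum_x\tau(a,x)m(x)\,\tau\psi(x)\le\sqrt2\,\Psi$.
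\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:glue}]
Let $b$ be a discovered leaf in the support of $\phi$. If $b$ has no heavy ancestor, then $\Lambda_b<\lambda$. Otherwise $b\in K_v$ for a unique $v\in\cH$, and
\[
\Lambda_b\le\Lambda_v+\sum_{x\in K_v}m(x)X_{x\wedge b}(x).
\]
Here $\Lambda_v\le\lambda$ unless $v$ is the second child of a light vertex $u$, in which case $\Lambda_v\le\lambda+J_u$.

For $w\in K_v$, a vertex $x$ of $G_w$ that lies in $K(a)\setminus K_v$ is attached, at the time $w$ is discovered, to an ancestor of $v$. So by \eqref{eq:mono},
\[
X_w(x)\le\bP(x\in K_v\mid\cF_w)+X_v(x).
\]
Use this with $w=x\wedge b$, and apply \eqref{eq:identity} to the search of $K_v$ in $G_v$. With \eqref{eq:g} and \eqref{eq:cross}, this gives
\[
\bE\Big[\sum_{x,b\in K_v}m(x)\phi(b)X_{x\wedge b}(x)\Bigm|\cF_v\Big]\le\Psi_v+R_v(\phi)\le\Psi_v+\sqrt{8\Gamma_v\Psi_v\Phi_v}.
\]
Lemma~\ref{lem:heavy} shows that $\bE\sum_{v\in\cH}\Psi_v\le4\Psi/\lambda$ and $\bE\sum_{v\in\cH}\Gamma_v\Psi_v\le4\Psi$. Each $b$ receives at most one term $J_u$, so these terms are controlled by Lemma~\ref{lem:jump} and the Cauchy--Schwarz inequality. Substituting in the first relation of \eqref{eq:first}, we arrive at
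\[
\frac\Psi2\le\lambda\Phi+\big(\sqrt2(\lambda+1)\Psi\Phi\big)^{1/2}+\frac{4\Psi}\lambda+(32\,\Psi\Phi)^{1/2}.
\]
Since $4/\lambda<1/2$ and $\Psi$ is finite, it follows that $\Psi\le C\Phi$ for an absolute constant $C$.
\end{proof}

\section{Conclusion}\label{sec:conc}

Theorem~\ref{thm:main} does not reach graphs of subexponential growth. In particular, it does not decide for which $d$ the forest of $\Z^d$ is connected. We expect its conclusions to hold on every unimodular transitive graph of superpolynomial growth. Exponential growth was used in only two places: in Proposition~\ref{prop:hutch}, and to keep the number $L$ of segments bounded in the proof of Proposition~\ref{prop:escape}. A version of Lemma~\ref{lem:plant} for paths whose length is a power of $\chi$ would deal with the second of these.

There is also a finite counterpart, closer to the setting of \cite{AB}. For transitive graphs with $n$ vertices, bounded degree and diameter $O(\log n)$, we expect the macroscopic tree of multi-source invasion to disappear when the number of uniformly chosen sources passes $n^{1/3}$. Proposition~\ref{prop:glue} applies to such graphs as it stands. Step~1, however, would have to be refined to handle clusters as large as those of the critical window.

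\end{document}
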